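# Completeness of the Nahm transform for all finite-energy monopoles on $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Charbonneau and Nagy constructed $\mathrm{SU}(N)$ monopoles with arbitrary symmetry breaking from a class of Nahm data. We enlarge this class and prove that the Nahm transform is then a bijection onto all finite-energy $\mathrm U(N)$ monopoles. We assume no boundary condition, no genericity and no restriction on the symmetry breaking. Consequently, for every compact structure group, finite energy implies the standard asymptotic form of a monopole, with estimates on all derivatives.

## 1. Introduction

A *monopole* is a Hermitian bundle $E\to\mathbb R^3$ of rank $N$, with a smooth unitary connection $\nabla$ and a skew-Hermitian endomorphism $\Phi$, such that $F_\nabla=*\nabla\Phi$. Its energy is $\frac1{4\pi}\int(|F_\nabla|^2+|\nabla\Phi|^2)$. Nahm [N] proposed that monopoles correspond to solutions of a system of ordinary differential equations.

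### Previous results

- For $\mathrm{SU}(2)$, Hitchin [H] proved the correspondence and Nakajima [Na] gave an analytic proof. In this case finite energy is known to imply the usual asymptotics [JT, F].
- Hurtubise and Murray [HM] proved the correspondence for the classical groups. They assume boundary conditions, maximal symmetry breaking and generic spectral data.
- For arbitrary symmetry breaking, and starting from boundary conditions, Jarvis [J] classified monopoles by rational maps and Mendizabal [Me] constructed hyperkähler moduli spaces. Special families of Nahm data were studied by Dancer [Da] and Schult [S].
- Charbonneau and Nagy [CN, Theorem 5.1] proved that a class of Nahm data with reducible poles produces monopoles with prescribed, arbitrary symmetry breaking.

The last theorem does not say whether the construction is injective, or which monopoles it produces. The inverse transform is announced in [CN] for a companion paper, which to my knowledge has not appeared. That finite energy implies the expected asymptotics in general is described as unproved in [CN, §1]; see also [Me, §2.2]. We settle both questions.

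### Nahm data

Let $S=\mathbb C^2$, with Pauli matrices satisfying $\sigma_j\sigma_k=\delta_{jk}+i\epsilon_{jkl}\sigma_l$. Repeated indices are summed and $r=|x|$. With $\phi=-i\Phi$, the monopole equation is $[\nabla_j,\nabla_k]=i\epsilon_{jkl}\nabla_l\phi$. Nahm's equations for Hermitian matrices $T_j(t)$ are
$$[T_j,T_k]=i\epsilon_{jkl}\dot T_l. \tag{1}$$

Fix a finite set $\Lambda\subset\mathbb R$. Let $V$ be a Hermitian bundle with unitary connection over $\mathbb R\setminus\Lambda$, of finite rank on each component and of rank zero on the unbounded ones. We always trivialise $V$ by parallel transport, so it has limiting fibres $V_{\lambda\pm}$ at each $\lambda\in\Lambda$. By Lemma 1, *every* solution of (1) on $V$ satisfies
$$T_j(t)=-\frac{J_j^\pm}{t-\lambda}+T_j^\pm+O(|t-\lambda|^{1/2})\qquad(t\to\lambda\pm), \tag{2}$$
where $J^\pm$ is a representation of $\mathfrak{su}(2)$, that is, $[J_j^\pm,J_k^\pm]=i\epsilon_{jkl}J_l^\pm$.

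**Definition.** A *Nahm datum over $\Lambda$* consists of such a bundle $V$, a solution $T$ of (1), and for each $\lambda\in\Lambda$:

- finite-dimensional Hermitian spaces $V_\lambda$ and $W_\lambda$,
- isometric embeddings $\iota_\pm:V_\lambda\to V_{\lambda\pm}$,
- a linear map $Q_\lambda:S\otimes W_\lambda\to V_\lambda$,

such that
$$J_j^\pm\iota_\pm=0,\qquad \iota_+^*T_j^+\iota_+-\iota_-^*T_j^-\iota_-=\tfrac12Q_\lambda\sigma_jQ_\lambda^*. \tag{3}$$
Isomorphisms are unitary maps preserving all this structure.

Decompose $(\iota_\pm V_\lambda)^\perp\subset V_{\lambda\pm}$ into irreducible representations. The *type* of the datum is the list containing a pair $(\lambda,\mp k)$ for each summand of dimension $k$, together with $\dim W_\lambda$ copies of $(\lambda,0)$, for all $\lambda\in\Lambda$.

### Results

We write $O_*(r^m)$ for a quantity whose $p$-th derivatives are $O(r^{m-p})$ for every $p\ge0$. Derivatives are taken with the Euclidean connection and the connection $\nabla^\infty$ below.

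**Theorem A.** *The Nahm transform $\mathsf E(\mathcal N)$ of any Nahm datum $\mathcal N$, defined in §3, is a monopole. There is a direct sum $(E^\infty,\nabla^\infty)$ of Hermitian line bundles with connection over $S^2$, one for each pair $(\lambda,k)$ in the type, with the following properties. Put $\mu=i\lambda$ and $\kappa=ik$ on the corresponding line bundle. Then $F_{\nabla^\infty}=\frac12\kappa\,\mathrm{vol}_{S^2}$, and outside a ball there is a unitary identification of $\mathsf E(\mathcal N)$ with the pull-back of $E^\infty$ in which*
$$\nabla=\nabla^\infty+O_*(r^{-2}),\qquad \Phi=\mu-\frac\kappa{2r}+O_*(r^{-2}),\qquad \nabla\Phi=\frac{\kappa\,dr}{2r^2}+O_*(r^{-3}). \tag{4}$$
*The energy is $-\operatorname{tr}(\mu\kappa)=\int\dim V_t\,dt$.*

**Theorem B (main theorem).** *For every finite-energy monopole, the eigenvalues of $\phi$ converge at infinity. If the limits lie in $\Lambda$, the monopole is isomorphic to $\mathsf E(\mathcal N)$ for a Nahm datum $\mathcal N$ over $\Lambda$, unique up to isomorphism. More precisely, $\mathsf E$ is an equivalence between the groupoids of these data and of these monopoles.*

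*In particular, gauge classes of such $\mathrm{SU}(N)$ monopoles correspond bijectively to isomorphism classes of data whose type has $N$ entries and satisfies $\operatorname{tr}\mu=0$.*

**Corollary C.** *Let $G$ be any compact Lie group. Every finite-energy $G$-monopole on $\mathbb R^3$ satisfies (4) in a suitable $G$-gauge. Here $\nabla^\infty$ is a $G$-connection over $S^2$ with curvature $\frac12\kappa\,\mathrm{vol}_{S^2}$, and $\mu,\kappa$ are commuting parallel sections of its adjoint bundle.*

Theorem B and Corollary C are the principal new results. Theorem A extends [CN, Theorem 5.1] to all derivatives and to a larger class of data. In [CN] the error in (2) must be $O(|t-\lambda|)$, the constant term must be block diagonal with respect to the irreducible summands, and $\dim W_\lambda\le\dim V_\lambda$. An enlargement is necessary for surjectivity; see the example in §6. We make no claim about moduli space metrics.

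### Method and credit

The difficulty in the inverse transform is that the Dirac operator of the monopole is not Fredholm when $t$ is a limiting eigenvalue. We avoid asymptotic analysis at these points by using a positivity property. If $G_t(x,y)$ is the Green function, then $(-\partial_t^2+|x-y|^2)G_t(x,y)$ is a positive measure in $t$ with values in kernels. Its density controls the harmonic spinors up to $\Lambda$, and its atoms give the spaces $W_\lambda$.

The algebra follows the reciprocity of Corrigan and Goddard [CG]. Formulas (25) and (27) are versions of the ADHM Green function formula [CFGT] and of Osborn's identity [O]. Harmonic spinors on bounded domains were used by Donaldson [Do] and Li [L]. Boundary conditions of the kind (3) appear in [HM] and [GW]. Lemma 1 uses Kronheimer's gradient flow [K] and an indicial computation as in [MW].

## 2. Every solution of Nahm's equations has at worst simple poles

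**Lemma 1.** *Every Hermitian solution of (1) on an open interval satisfies (2) at a finite endpoint.*

*Proof.* By translation and the symmetry $T(t)\mapsto-T(-t)$, it suffices to consider $T$ on $(0,t_0]$. Equation (1) reads $\dot T=\operatorname{grad}\Omega(T)$, where $\Omega(T)=-i\operatorname{tr}(T_1[T_2,T_3])$.

*Step 1: $|T|\le C/t$.* We have $\frac d{dt}(T_1+iT_2)=[T_3,T_1+iT_2]$, and cyclically. So $T_1+iT_2$ and $T_2+iT_3$ have constant spectrum. Hence there is $c>0$ with $|\dot T|\ge c|T|^2$ wherever $|T|\ge1/c$. Otherwise a limit of $T/|T|$ would be a nonzero commuting Hermitian triple for which these two matrices are both nilpotent and normal, which is impossible.

Since $\Omega$ is cubic, $y=|T|^2$ satisfies $\ddot y=6|\dot T|^2$. Thus $\ddot y\ge6c^2y^2$ wherever $y\ge c^{-2}$. For a large $K$ independent of $\varepsilon$, the function
$$y_*=K\big((t-\varepsilon)^{-2}+(t_0-t)^{-2}\big)$$
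satisfies $y_*\ge c^{-2}$ and $\ddot y_*\le6c^2y_*^2$ on $(\varepsilon,t_0)$. Therefore $y-y_*$ has no positive maximum, so $y\le y_*$. Let $\varepsilon\to0$.

*Step 2: the residue.* As a function of $s=-\log t$, the triple $Z=-tT$ is a bounded gradient trajectory of $\Omega-\frac12|Z|^2$. The critical points are the representations $J$. The Hessian at $J$ is $\mathcal A-1$, where $(\mathcal AX)_l=-i\epsilon_{ljk}[J_j,X_k]$.

Decompose the matrices under $\operatorname{ad}J$. On $(\text{spin }\ell)\otimes\mathbb C^3$, the operator $\mathcal A$ is minus the scalar product of the spin $\ell$ and spin $1$ generators. Its eigenvalues are $-\ell$, $1$, $\ell+1$ on the summands of spin $\ell+1$, $\ell$, $\ell-1$, when these are present. The multiplicity of the eigenvalue $1$ is therefore the dimension of the unitary orbit of $J$.

The function is thus Morse–Bott, so the trajectory converges exponentially to some $J$. That is, $X=T+J/t$ is $O(t^{\gamma-1})$ for some $\gamma\in(0,1)$, which we may take irrational.

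*Step 3: the remainder.* We have $\dot X=-\mathcal AX/t+\operatorname{grad}\Omega(X)$. The component $X_a$ for the eigenvalue $a$ of $\mathcal A$ satisfies $\frac d{dt}(t^aX_a)=O(t^a|X|^2)$. Integrate from $0$ if $a\ge1$, and from $t_0$ if $a\le0$. This gives $X=O(1+t^{2\gamma-1})$.

After finitely many repetitions, $X$ is bounded. One more integration shows that $X_0$ converges with error $O(t)$, and that $X_a=O(t^{1/2})$ for $a\ne0$. ∎

## 3. From Nahm data to monopoles

We write $[\![f]\!]=f(\lambda+)-f(\lambda-)$. The matrices $\tau_j=-\sigma_j^{\mathsf T}$ act on $S^*$ and satisfy the Pauli relations. A map $a:X\to S\otimes X'$ is a column with entries $a_1,a_2$. Let $\tilde a:S^*\otimes X\to X'$ be the row $(a_1,a_2)$. Then
$$\widetilde{\sigma_ja}=-\tilde a\tau_j,\qquad \tilde a\,\tilde c^{\,*}=\operatorname{tr}_S(ac^*),\qquad \operatorname{tr}_{S^*}(\tilde a^*\tilde c)=a^*c. \tag{5}$$

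### 3.1 The transform

Let $\mathcal H$ be the space of sections $\eta$ of $V$ that are $H^1$ on each component and satisfy $\eta(\lambda\pm)=\iota_\pm\eta(\lambda)$ for some $\eta(\lambda)\in V_\lambda$. For such $\eta$, the function $|\eta|$ is continuous with compact support. Moreover $J_j^\pm\eta(\lambda\pm)=0$ and $\eta(t)-\eta(\lambda\pm)=o(|t-\lambda|^{1/2})$. Together with the Poincaré and Hardy inequalities, this gives
$$\|\eta\|+\|T_j\eta\|\le C\|\dot\eta\|,\qquad \lim_{t\to\lambda\pm}\langle\eta,T_j\eta'\rangle=\langle\eta(\lambda),\iota_\pm^*T_j^\pm\iota_\pm\eta'(\lambda)\rangle \tag{6}$$
for $\eta,\eta'\in\mathcal H$. Only the first condition in (3) is used here.

Let $\mathcal K=L^2(S^*\otimes V)\oplus\bigoplus_\lambda W_\lambda$, and let $b$ be the inclusion of the first summand. Let $M$ be multiplication by $t$ on the first summand and by $\lambda$ on $W_\lambda$. Put $q_\lambda=\widetilde{Q_\lambda^*}$ and $Y=\tau_j(x_j-T_j)$, and define
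$$\mathcal D_x:S^*\otimes\mathcal H\to\mathcal K,\qquad \mathcal D_x\eta=\big(\dot\eta+Y\eta,\ (q_\lambda\eta(\lambda))_\lambda\big).$$

By (1), $Y^2=\sum_j(x_j-T_j)^2+\dot Y$. By (5),
$$q_\lambda^*q_\lambda=\tfrac12Q_\lambda Q_\lambda^*-\tfrac12\tau_j\otimes Q_\lambda\sigma_jQ_\lambda^*.$$
Integrating by parts with (6) and (3), we get
$$\|\mathcal D_x\eta\|^2=h_x(\eta):=\|\dot\eta\|^2+\sum_j\|(x_j-T_j)\eta\|^2+\tfrac12\sum_\lambda|Q_\lambda^*\eta(\lambda)|^2. \tag{7}$$
By (6) and the inequality $\sup|\eta|^2\le2\|\eta\|\|\dot\eta\|$,
$$\|\dot\eta\|^2+r^2\|\eta\|^2+r\sup|\eta|^2\le Ch_x(\eta). \tag{8}$$

Adjoints are taken with respect to $\mathcal H\subset L^2\subset\mathcal H'$. The form $h_x$ does not involve $S^*$. So $\mathcal D_x^*\mathcal D_x=1\otimes\mathcal L_x$ for an isomorphism $\mathcal L_x:\mathcal H\to\mathcal H'$, whose inverse we call $\mathcal G_x$. From (7),
$$\partial_k\mathcal L_x=2(x_k-T_k),\qquad \mathcal L_x(t\eta)=t\mathcal L_x\eta-2\dot\eta. \tag{9}$$

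The space $E_x=\ker\mathcal D_x^*$ is finite-dimensional, since the first components of its elements solve an ordinary differential equation. The projection onto it is $\Pi_x=1-\mathcal D_x\mathcal G_x\mathcal D_x^*$, which is smooth in $x$. Let $v_x:E_x\to\mathcal K$ be the inclusion. The **Nahm transform** $\mathsf E(\mathcal N)$ is the bundle $E$ with the projected connection and with $\phi=v^*Mv$.

For a real Lipschitz function $f(t)$ we have $\mathcal D_x(f\eta)=f(M)\mathcal D_x\eta+b\dot f\eta$. Hence
$$\mathcal D_x^*f(M)v_y=\big(f\,\tau\cdot(x-y)-\dot f\big)b^*v_y. \tag{10}$$

Regard $v$ as a section of $\operatorname{Hom}(E,\mathcal K)$. Then $\nabla_kv$ and $v\phi-Mv$ take values in $E_x^\perp$, and $\mathcal D_x^*$ sends them to $-\tau_kb^*v$ and $b^*v$. With $\chi=\mathcal Gb^*v$, this gives
$$\nabla_kv=-\mathcal D_x\tau_k\chi,\qquad v\phi-Mv=\mathcal D_x\chi. \tag{11}$$
It follows that
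$$[\nabla_j,\nabla_k]=(\nabla_jv)^*\nabla_kv-(\nabla_kv)^*\nabla_jv=2i\epsilon_{jkl}\,\chi^*\tau_l\mathcal L\chi,$$
$$\nabla_l\phi=(\nabla_lv)^*Mv+v^*M\nabla_lv=2\chi^*\tau_l\mathcal L\chi.$$
So $\mathsf E(\mathcal N)$ is a monopole.

### 3.2 The rank

The operator $\mathcal D_x$ is injective and Fredholm. Restrict it to the sections that vanish on $\Lambda$ and at the midpoints of the bounded components. This subspace has codimension
$$\sum_\lambda(2\dim V_\lambda+\dim V_{\lambda+}+\dim V_{\lambda-}).$$
On it, $\mathcal D_x$ differs by a compact operator from the direct sum, over the half-intervals, of the operators $\partial_t+\tau\cdot J^\pm/(t-\lambda)$, with zero $W$-components.

This model is injective. Its cokernel is the sum of the $W_\lambda$ and of the spaces of $L^2$ solutions of $\dot\eta=\tau\cdot J^\pm\eta/(t-\lambda)$. If $R$ is irreducible of dimension $k$, then $\tau\cdot J$ on $S^*\otimes R$ has the eigenvalue $\frac{k-1}2$ with multiplicity $k+1$, and $-\frac{k+1}2$ with multiplicity $k-1$. So $R$ contributes $k+1$ solutions.

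Let $n_\lambda^\pm$ be the number of irreducible summands of $(\iota_\pm V_\lambda)^\perp$. The cokernel of the model has dimension
$$\sum_\lambda\Big(\dim W_\lambda+\sum_\pm(\dim V_{\lambda\pm}+\dim V_\lambda+n_\lambda^\pm)\Big).$$
Subtracting the codimension gives $\operatorname{rank}E=\sum_\lambda(\dim W_\lambda+n_\lambda^++n_\lambda^-)$. This is the number of entries in the type.

### 3.3 Asymptotics: end of the proof of Theorem A

We use the model solutions of [CN]. Put $n=x/r$. For each irreducible summand $R\subset(\iota_\pm V_\lambda)^\perp$, of dimension $k$, let $\ell_R\subset S^*\otimes R$ be the line on which $\tau\cdot n=\mp1$ and $J^\pm\cdot n=\mp\frac{k-1}2$. This is an extremal weight line, so $\tau\cdot J^\pm=\frac{k-1}2$ on it.

Give $\ell_R\to S^2$ the projected connection, and put $\mu=i\lambda$ and $\kappa=\mp ik$ on it. Let $E^\infty$ be the sum of all the $\ell_R$ and of the trivial bundles $W_\lambda$, on which $\mu=i\lambda$ and $\kappa=0$.

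Choose real cutoffs $\zeta_\lambda$ with small disjoint supports, equal to $1$ near $\lambda$. Define $a^0_x:E^\infty_n\to\mathcal K$ as follows.

- A vector $e\in\ell_R$ is sent to the function supported in $\pm(t-\lambda)>0$ given by
$$\zeta_\lambda\,\frac{(2r)^{k/2}}{\sqrt{(k-1)!}}\,|t-\lambda|^{(k-1)/2}\exp(-r|t-\lambda|)\,e.$$
- A vector $\omega\in W_\lambda$ is sent to $(f,\omega)$, where for $\pm(t-\lambda)>0$
$$f=\pm\tfrac12\zeta_\lambda\exp(-r|t-\lambda|)(1\mp\tau\cdot n)\iota_\pm q_\lambda^*\omega.$$

Without the cutoffs, these functions solve $\dot f=(\tau\cdot x+\tau\cdot J^\pm/(t-\lambda))f$. In both cases they satisfy $\iota_+^*f(\lambda+)-\iota_-^*f(\lambda-)=q_\lambda^*\omega$, with $\omega=0$ in the first case. So $\mathcal D_x^*a^0$ has no boundary terms. It involves only $\dot\zeta_\lambda$ and the bounded, $x$-independent matrices $T_j+J_j^\pm/(t-\lambda)$.

Different summands of $E^\infty$ are mapped into fixed, mutually orthogonal, $M$-invariant subspaces. Powers of $r\partial_r$ multiply the profiles by polynomials in $r|t-\lambda|$. In the first case the squared profile, without cutoff, is a probability density with mean $\lambda\pm k/(2r)$. In the second case $f=O_*(r^{-1/2})$ in $L^2$. Therefore the isometry $a=a^0(a^{0*}a^0)^{-1/2}$ satisfies
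$$\begin{gathered}
a=O_*(1),\qquad \mathcal D_x^*a=O_*(1)\ \text{in }L^2,\qquad iMa-a\mu=O_*(r^{-1}),\\
a^*\nabla^\infty a=O_*(r^{-2}),\qquad ia^*Ma=\mu-\frac\kappa{2r}+O_*(r^{-2}).
\end{gathered} \tag{12}$$

On a shell $r_0\le r\le2r_0$, give $\mathcal H$ the norm $(\|\dot\eta\|^2+r_0^2\|\eta\|^2)^{1/2}$. By (6) and (8), $\mathcal D_x$ and $\mathcal G_x$ are bounded uniformly in $r_0\ge1$. The operator $\mathcal D_x$ is affine in $x$. Both $\partial_k\mathcal D_x$ and the inclusion $L^2\to\mathcal H'$ have norm at most $1/r_0$. Thus $\mathcal D_x\mathcal G_x=O_*(r^{-1})$ as a map $L^2\to\mathcal K$, and
$$c:=(1-\Pi)a=\mathcal D\mathcal G\mathcal D^*a=O_*(r^{-1}).$$

For large $r$, the map $(a-c)(1-c^*c)^{-1/2}$ is an isometry from $E^\infty$ into $E$. It is onto by §3.2. Since $c^*a=c^*c$, we have
$$ic^*Ma=c^*c\,\mu+c^*(iMa-a\mu)=O_*(r^{-2}).$$
Also $c^*\nabla^\infty a$ and $\nabla^\infty c$ are $O_*(r^{-2})$. With (12), this proves the first two estimates in (4).

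Write $\nabla=\nabla^\infty+A$. The monopole equation gives
$$*F_{\nabla^\infty}-\frac{\kappa\,dr}{2r^2}=[A,\mu]+O_*(r^{-3}).$$
The left side is homogeneous of degree $-2$ and commutes with $\mu$, whereas $[A,\mu]$ is orthogonal to the commutant of $\mu$. So the left side vanishes and
$$[A,\mu]=O_*(r^{-3}). \tag{13}$$
This gives the curvature of $\nabla^\infty$ and the third estimate in (4).

Finally, $\nabla^*\nabla\Phi=0$. By Stokes' theorem the energy is
$$-\operatorname{tr}(\mu\kappa)=\sum_\lambda\lambda(\dim V_{\lambda-}-\dim V_{\lambda+})=\int\dim V_t\,dt.\qquad∎$$

### 3.4 A reformulation of (11)

**Lemma 2.** *Fix a Nahm datum and any monopole $E$. Let $v_x:E_x\to\mathcal K$ and $\chi_x:E_x\to S^*\otimes\mathcal H$ be any maps depending smoothly on $x$. Write them as*
$$v_x=\sqrt{2\pi}\,\big(\tilde u_t(x)^*,\ (w_\lambda(x)^*)_\lambda\big),\qquad \chi_x=\tfrac12\sqrt{2\pi}\,\tilde\psi_t(x)^*, \tag{14}$$
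*with $u_t(x),\psi_t(x):V_t\to S\otimes E_x$ and $w_\lambda(x):W_\lambda\to E_x$. Put $D_t=\sigma_j\nabla_j+\phi-t$. Then (11) is equivalent to*
$$D_tu=2\dot\psi,\qquad D_t\sigma_ju=2\psi(T_j-x_j),\qquad D_\lambda(1_S\otimes w_\lambda)=\psi_\lambda Q_\lambda. \tag{15}$$

*Proof.* Let Greek indices run from $0$ to $3$. Put $\sigma_0=1$, $\nabla_0=\phi-t$, $Z_0=\dot\psi$ and $Z_j=\psi(T_j-x_j)$. By (5), the adjoint of (11) is
$$2\nabla_\alpha u=\sigma_\beta\sigma_\alpha Z_\beta,\qquad 2\nabla_\alpha w_\lambda=\operatorname{tr}_S(\sigma_\alpha\psi_\lambda Q_\lambda).$$
Equations (15) read
$$\sigma_\alpha\sigma_\beta\nabla_\alpha u=2Z_\beta,\qquad \sigma_\alpha\otimes\nabla_\alpha w_\lambda=\psi_\lambda Q_\lambda.$$
The two systems are equivalent because $\operatorname{tr}(\sigma_\alpha\sigma_\beta)=2\delta_{\alpha\beta}$ and $\sigma_\alpha X\sigma_\alpha=2\operatorname{tr}X$ for $X\in\operatorname{End}S$. ∎

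## 4. From monopoles to Nahm data

In this section $E$ is an arbitrary monopole of finite energy.

**Lemma 3.** *At infinity, $|\nabla\phi|\to0$ and each ordered eigenvalue of $\phi$ converges.*

*Proof.* The monopole lifts to a translation-invariant Yang–Mills connection on $\mathbb R^4$. By [U, Theorem 3.5], a Yang–Mills connection on the unit ball with sufficiently small $\|F\|_{L^2}$ satisfies $|F(0)|\le C\|F\|_{L^2}$. Hence $|\nabla\phi|\to0$.

An ordered eigenvalue $\phi_i$ is Lipschitz, with $|d\phi_i|\le|\nabla\phi|\in L^2\cap L^\infty$. By the Sobolev inequality, $\phi_i-c_i\in L^6$ for some constant $c_i$. A Lipschitz function in $L^6$ tends to zero. ∎

Fix a finite set $\Lambda$ containing the limits. The monopole equation gives
$$D_t^*D_t=L_t:=\nabla^*\nabla+(\phi-t)^2,\qquad D_tD_t^*=L_t+2\sigma_j(\nabla_j\phi).$$
For **every** real $t$, let $V_t$ be the $L^2$ kernel of $D_t^*$. Let $\psi_t:V_t\to L^2(S\otimes E)$ be the inclusion and $P_t=\psi_t\psi_t^*$ the orthogonal projection.

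### 4.1 The Green function

On a ball $B$, the operator $L_t:H^1_0(B)\to H^{-1}(B)$ has an inverse $G_t^B$, smooth in $t\in\mathbb R$. Put $m(t)=\max(0,|t|-\|\phi\|_\infty)$ and $\Delta=\partial_j\partial_j$. Kato's inequality and the maximum principle give $|G_t^Bf|\le(-\Delta+m(t)^2)^{-1}|f|$.

For $f\in C_c^\infty$ there is at most one solution of $L_tf'=f$ tending to zero at infinity, since solutions of the homogeneous equation have subharmonic modulus. By elliptic estimates, $G_t^Bf$ converges in $C^\infty_{\rm loc}$ to such a solution $G_tf$ as $B\uparrow\mathbb R^3$. By the same compactness and uniqueness, $G_tf$ is continuous in $t\in\mathbb R$ with values in $C^\infty_{\rm loc}$.

Write $\rho=|x-y|$. The kernel $G_t(x,y)$ is Hermitian and, by elliptic estimates, jointly continuous in $(t,x,y)$ for $x\ne y$. The bound above and the standard singularity of a Green function give
$$|G_t(x,y)|\le\frac{e^{-m(t)\rho}}{4\pi\rho},\qquad \lim_{y\to x}4\pi\rho\,G_t(x,y)=1. \tag{16}$$

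For a test spinor $g$ supported in $B$, the spinor $D_tG_t^BD_t^*g$ is the orthogonal projection of $g$ onto $D_tH_0^1(B)$. These spaces increase with $B$, and their union is dense in $V_t^\perp$. So for all real $t$,
$$P_tg=g-D_tG_tD_t^*g. \tag{17}$$
In particular, $\langle g,P_tg'\rangle$ is continuous on $\mathbb R$ for test spinors $g,g'$.

### 4.2 Away from $\Lambda$

Let $t\notin\Lambda$. Then $(\phi-t)^2$ is bounded below by a positive constant near infinity. With the Kato and Sobolev inequalities, this shows that $L_t:H^1\to H^{-1}$ is coercive. Its inverse is $G_t$.

Conjugation by $e^{\varepsilon\sqrt{1+r^2}}$ changes $L_t$ by $O(\varepsilon)$ in norm. So $G_t$ and $P_t$ are bounded, and smooth in $t$, also on spaces with a small exponential weight.

By Lemma 3, each $s\in V_t$ satisfies $\Delta|s|\ge c^2|s|$ outside a ball independent of $s$, for some $c>0$. Thus elements of $V_t$ decay exponentially, uniformly on the unit ball of $V_t$, and $V_t$ is finite-dimensional. For large $|t|$ the inequality holds everywhere, so $V_t=0$.

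The spaces $V_t$ therefore form a smooth bundle over $\mathbb R\setminus\Lambda$, of rank zero on the unbounded components. Give it the projected connection, and put
$$T_j=\psi^*x_j\psi,\qquad u=2G\psi.$$

The following calculations take place in the weighted spaces. We have $D^*\dot\psi=\psi$, $P\dot\psi=0$ and $D^*x_j\psi=-\sigma_j\psi$. By (17),
$$Du=2\dot\psi,\qquad D\sigma_ju=2\psi(T_j-x_j). \tag{18}$$
It follows that $\dot T_l=-2\psi^*\sigma_lG\psi$ and $T_jT_k=\psi^*x_jx_k\psi-\psi^*\sigma_j\sigma_kG\psi$. So $T$ solves (1), and Lemma 1 gives (2).

Next,
$$\dot G=2G(\phi-t)G,\qquad [x_j,G]=-2G\nabla_jG.$$
These imply the following three identities:
$$\dot u=\sigma_ju(T_j-x_j), \tag{19}$$
$$u\psi^*=2GP=2G-(\dot G-\sigma_j[x_j,G])D^*, \tag{20}$$
$$-\ddot G+[x_j,[x_j,G]]=4G(\operatorname{tr}_SP)G=\tilde u\tilde u^*. \tag{21}$$
For (19), use (18) and $\sigma_jD\sigma_j=-\sigma_j\nabla_j+3(\phi-t)$. Both sides then equal $G(2\sigma_j\nabla_j+6(\phi-t))G\psi$. For (20), use $2GDG=\dot G-\sigma_j[x_j,G]$. In (21), the first two expressions both equal
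$$8G\big(1+\nabla_jG\nabla_j-(\phi-t)G(\phi-t)\big)G.$$

### 4.3 Positivity

The operator $[x_j,[x_j,G_t]]$ has kernel $\rho^2G_t(x,y)$.

**Lemma 4.** *For $f\in C_c^\infty(E)$, the distribution*
$$\nu_f=-\partial_t^2\langle f,G_tf\rangle+\langle f,[x_j,[x_j,G_t]]f\rangle$$
*is a positive measure on all of $\mathbb R$. Moreover:*

*(a) The forms $\langle f,\dot G_tf'\rangle$ on test sections have one-sided limits at each $\lambda\in\Lambda$, and $K_\lambda:=-[\![\dot G]\!]$ is positive semidefinite.*

*(b) For every ball $B$ and every $p$, we have $\int_{\mathbb R\setminus\Lambda}\|u_t\|^2_{C^p(B)}\,dt<\infty$.*

*Proof.* Multiplication by $x_j$ preserves $H_0^1(B)$ and $H^{-1}(B)$. So the first equality in (21) holds for $G_t^B$, for all real $t$, with $P$ replaced by $1-D_tG_t^BD_t^*$. This operator is an orthogonal projection in $L^2(B)$, so its partial trace is nonnegative. Hence the analogue of $\nu_f$ on $B$ is a nonnegative function. Letting $B\uparrow\mathbb R^3$ shows, by dominated convergence, that $\nu_f\ge0$.

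It follows that $\partial_t\langle f,G_tf\rangle$ is locally of bounded variation, with jump $-\nu_f(\{\lambda\})$ at $\lambda$. Polarisation gives (a).

To prove (b), test $\nu_f$ against $\zeta(\varepsilon t)$, where $\zeta$ is a cutoff equal to $1$ near $0$, and let $\varepsilon\to0$. The second-derivative term tends to zero because $\langle f,G_tf\rangle$ is bounded. By (16),
$$\nu_f(\mathbb R)\le\frac{1+\|\phi\|_\infty\operatorname{diam}\operatorname{supp}f}{2\pi}\,\|f\|_{L^1}^2.$$

Away from $\Lambda$ we have $\nu_f=|\tilde u_t^*f|^2dt$. Letting $f$ tend to a delta function, Fatou's lemma gives $\int|u_t(x)|^2dt\le N/(2\pi)$ for every $x$.

Since $L_tu_t=2\psi_t$, the elliptic equation $(L_t+2\sigma_j(\nabla_j\phi))L_tu_t=0$ holds. Its interior estimates are uniform for bounded $t$, and $u_t=0$ for large $|t|$. This gives (b). ∎

### 4.4 The data at a point $\lambda\in\Lambda$

**The maps $\iota_\pm$.** By (18) and Lemma 4(b), $t\mapsto\psi_t$ is $H^1$ on each component, with values in $C^p(B)$. So it has limits $\psi_{\lambda\pm}$ in $C^\infty_{\rm loc}$. These map $V_{\lambda\pm}$ into $L^2$, by Fatou's lemma.

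The continuity in (17) gives $\psi_{\lambda\pm}\psi_{\lambda\pm}^*=P_\lambda$. Therefore $V_\lambda$ is finite-dimensional, and
$$\psi_{\lambda\pm}=\psi_\lambda\iota_\pm^* \tag{22}$$
for unique isometric embeddings $\iota_\pm:V_\lambda\to V_{\lambda\pm}$.

By (18) and Lemma 4(b), $\psi_t(x)T_j(t)$ is square-integrable in $t$ for each $x$. By (2), this forces $\psi_{\lambda\pm}J_j^\pm=0$, that is, $J_j^\pm\iota_\pm=0$.

Thus $\mathcal H$ is defined and (6) holds. For every test spinor $g$, the section $\eta_g(t)=\psi_t^*g$ lies in $\mathcal H$. The values $\eta_g(\lambda)$ fill $V_\lambda$.

**The space $W_\lambda$ and the map $Q_\lambda$.** Let $g$ be a test spinor orthogonal to $V_\lambda$. Then $\eta_g(\lambda)=0$, so
$$p(t):=\langle g,P_tg\rangle=|\eta_g(t)|^2=o(|t-\lambda|).$$
By (17) and Lemma 4(a), $\dot p$ has one-sided limits at $\lambda$, with jump $\langle D_\lambda^*g,K_\lambda D_\lambda^*g\rangle$. Both limits must be zero. The Cauchy–Schwarz inequality for $K_\lambda$ now gives
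$$\langle g,D_\lambda(s\otimes K_\lambda f)\rangle=0\qquad(s\in S,\ f\in C_c^\infty(E)).$$
Since $V_\lambda$ is finite-dimensional, the distribution $D_\lambda(s\otimes K_\lambda f)$ lies in $V_\lambda$. In particular $L_\lambda K_\lambda f=0$, so $K_\lambda f$ is smooth.

Let $W_\lambda=K_\lambda C_c^\infty(E)$, with inner product $\langle K_\lambda f,K_\lambda f'\rangle_{W_\lambda}=\langle f,K_\lambda f'\rangle$. The map $W_\lambda\to\operatorname{Hom}(S,V_\lambda)$ induced by $D_\lambda$ has only parallel sections in its kernel. So $W_\lambda$ is finite-dimensional.

The inclusion $w_\lambda:W_\lambda\to C^\infty(E)$ satisfies the first of the following equations, and the second defines $Q_\lambda$:
$$K_\lambda=w_\lambda w_\lambda^*,\qquad D_\lambda(1_S\otimes w_\lambda)=\psi_\lambda Q_\lambda. \tag{23}$$

**The jump condition.** By (20), $u_t\psi_t^*g$ has one-sided limits as a distribution, and
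$$[\![u\psi^*g]\!]=K_\lambda D_\lambda^*g=(1_S\otimes w_\lambda)Q_\lambda^*\eta_g(\lambda). \tag{24}$$
By (18), $\psi T_j\psi^*=x_jP+\frac12D\sigma_ju\psi^*$. The first term is weakly continuous on test spinors. So (23) and (24) give
$$[\![\langle\eta_g,T_j\eta_{g'}\rangle]\!]=\tfrac12\langle\eta_g(\lambda),Q_\lambda\sigma_jQ_\lambda^*\eta_{g'}(\lambda)\rangle.$$
By (6), this is the second condition in (3).

We have constructed a Nahm datum $\mathsf N(E)$ over $\Lambda$. The construction respects isomorphisms and direct sums.

### 4.5 The monopole is a summand of its double transform

**Proposition 5.** *There is a natural isometric bundle map $E\to\mathsf E(\mathsf N(E))$ that intertwines the connections and the Higgs fields.*

*Proof.* Define $v$ and $\chi$ by (14), using the $u,w,\psi$ just constructed. They are smooth in $x$, with values in $\mathcal K$ and $S^*\otimes\mathcal H$, by Lemma 4(b), (18) and (22).

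*The map $v_x$ is isometric.* Lemma 4, (21) and (23) give
$$(-\partial_t^2+\rho^2)G_t(x,y)=\tilde u_t(x)\tilde u_t(y)^*+\sum_\lambda\delta(t-\lambda)\,w_\lambda(x)w_\lambda(y)^*.$$
For $\rho>0$ this equation has a unique bounded solution in $t$, obtained by convolution with $e^{-\rho|t|}/(2\rho)$. Hence
$$G_s(x,y)=v_x^*\,\frac{e^{-\rho|M-s|}}{4\pi\rho}\,v_y. \tag{25}$$
Letting $y\to x$ and using (16), we get $v_x^*v_x=1$.

*Its image lies in $\ker\mathcal D_x^*$.* Equation (19) says $\partial_t\tilde u=\tilde uY$. So for $\eta\in S^*\otimes\mathcal H$,
$$(2\pi)^{-1/2}v_x^*\mathcal D_x\eta=\sum_\lambda\big(w_\lambda(x)q_\lambda\eta(\lambda)-[\![\tilde u(x)\eta]\!]\big).$$
The one-sided limits exist locally uniformly in $x$, by Lemma 4(b).

The right side vanishes if $\eta$ is supported away from $\Lambda$. By density, it vanishes whenever $\eta$ is zero on $\Lambda$. By (24), it also vanishes for $\eta=\zeta_\lambda\,\xi\otimes\eta_g$, where $\xi\in S^*$ and $\zeta_\lambda$ is a cutoff as in §3.3. These two kinds of section span $S^*\otimes\mathcal H$.

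*It intertwines the structures.* Equations (18) and (23) give (15), so (11) holds by Lemma 2. Projecting to $\ker\mathcal D_x^*$ gives $\Pi\nabla_kv=0$ and $\Pi Mv=v\phi$. ∎

## 5. The monopole determines the Nahm datum

**Proposition 6.** *For every Nahm datum $\mathcal N$ there is a natural isomorphism $\mathcal N\cong\mathsf N(\mathsf E(\mathcal N))$.*

*Proof.* Let $E=\mathsf E(\mathcal N)$. By Theorem A, §4 applies to $E$. We put hats on the spaces and maps forming $\mathsf N(E)$, and on the associated $u,w,\psi$.

Take $v$ and $\chi$ from §3.1, and define $u,w,\psi$ by (14). Then (15) holds. For $t\notin\Lambda$, the maps $u_t(x)$ and $\psi_t(x)$ are jointly smooth, because $v$ and $\chi$ solve ordinary differential equations in $t$. Since $\chi$ takes values in $S^*\otimes\mathcal H$, we have $\psi_t(x)\to\psi_\lambda(x)\iota_\pm^*$ as $t\to\lambda\pm$.

**Step 1: $\psi_t$ consists of harmonic spinors.** Use $\mathcal L\chi=b^*v$, (9), (11) and $\tau_kY\tau_k=-Y$. They give
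$$\mathcal L\tau_k\nabla_k\chi=-\tau_k(\partial_t+Y)\tau_k\chi-2Y\chi=-3\dot\chi-Y\chi,$$
$$\mathcal L(\chi\phi-t\chi)=(\partial_t+Y)\chi+2\dot\chi=3\dot\chi+Y\chi.$$
Thus $\tau_k\nabla_k\chi+\chi\phi-t\chi=0$. This says $D_t^*\psi_t=0$ for all real $t$. Differentiating in $t$ and using (15), we get
$$L_tu_t=2\psi_t,\qquad L_\lambda w_\lambda=0.$$

**Step 2: formula (25) holds for this $v$.** Fix $s$. Put $\gamma(t,\rho)=e^{-\rho|t-s|}/(4\pi\rho)$ and $G'(x,y)=v_x^*\gamma(M,\rho)v_y$. For $x\ne y$ we have $\Delta_x\gamma=(t-s)^2\gamma$. Also
$$L_s=L_t+2(t-s)(\phi-t)+(t-s)^2.$$
Apply $L_s$ in the variable $x$. Step 1 and (11), followed by (10), give
$$\begin{aligned}
L_sG'&=\chi_x^*\big(4\gamma b^*+2\mathcal D_x^*(M-s)\gamma+2\tau_k\mathcal D_x^*\partial_k\gamma\big)v_y\\
&=2\chi_x^*\Big(\gamma-(t-s)\gamma_t+\rho\gamma_\rho+\tau\cdot(x-y)\big((t-s)\gamma-\gamma_{t\rho}/\rho\big)\Big)b^*v_y.
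\end{aligned}$$
This is zero, because
$$(t-s)\gamma_t=-\rho|t-s|\gamma,\qquad \rho\gamma_\rho=-\gamma-\rho|t-s|\gamma,\qquad \gamma_{t\rho}=(t-s)\rho\gamma.$$

Near the diagonal, $G'$ is $v_x^*v_y/(4\pi\rho)$ plus a Lipschitz function, and $v_y^*v_y=1$. So $L_sG'=\delta$. Since $G'$ tends to zero at infinity, $G'=G_s$.

Now apply $-\partial_s^2+\rho^2$ and compare with §4.5. The densities agree, so $\operatorname{tr}_Su_t(x)u_t(y)^*=\operatorname{tr}_S\hat u_t(x)\hat u_t(y)^*$ for $t\notin\Lambda$. Applying $L_t$ in both variables gives the same identity for $\psi$ and $\hat\psi$. The atoms also agree. In particular, with Hilbert–Schmidt norms and $t\notin\Lambda$,
$$|u_t(x)|=|\hat u_t(x)|,\qquad |\psi_t(x)|=|\hat\psi_t(x)|,\qquad w_\lambda w_\lambda^*=\hat w_\lambda\hat w_\lambda^*. \tag{26}$$

**Step 3: the norm of $\psi_s$.** Fix any $s\in\mathbb R$ and $z\in V_s$. Let $\delta_z\in\mathcal H'$ be the point mass $z$ at $s$. Put $\theta=\mathcal G_x\delta_z$ and
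$$\beta(x)=\langle\delta_z,\mathcal G_x\delta_z\rangle=\sup_{\eta\ne0}\frac{|\langle z,\eta(s)\rangle|^2}{h_x(\eta)}.$$
Put $I=\langle(x_k-T_k)\theta,\mathcal G_x(x_k-T_k)\theta\rangle$. By (9),
$$-\Delta\beta=6\|\theta\|^2-8I.$$
Also by (9), $\mathcal L_x((t-s)\theta)=-2\dot\theta$. Hence
$$\langle\dot\theta,\mathcal G_x\dot\theta\rangle=-\tfrac12\operatorname{Re}\langle\dot\theta,(t-s)\theta\rangle=\tfrac14\|\theta\|^2.$$

On $S^*\otimes\mathcal H$ we have $\mathcal D_x^*b=-\partial_t+Y$. Summing over an orthonormal basis $\xi$ of $S^*$, and using $\Pi=1-\mathcal D\mathcal G\mathcal D^*$, we find
$$\frac\pi2|\psi_s(x)z|^2=\sum_\xi\|\Pi_xb(\xi\otimes\theta)\|^2=2\big(\|\theta\|^2-\tfrac14\|\theta\|^2-I\big).$$
Therefore
$$-\Delta\beta=2\pi|\psi_sz|^2. \tag{27}$$

By (8), $\beta\le C/r$, and $\beta>0$ if $z\ne0$. If $\psi_sz=0$, then $\beta$ is harmonic and so vanishes. Hence $\psi_s$ is injective for every $s$, including $s\in\Lambda$.

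Suppose $s\notin\Lambda$, so that $T$ is bounded on some interval $[s-\varepsilon,s+\varepsilon]$. For large $r$,
$$h_x(\eta)\ge\int_{s-\varepsilon}^{s+\varepsilon}\big(|\dot\eta|^2+(r-C)^2|\eta|^2\big)\ge2(r-C)\tanh\big((r-C)\varepsilon\big)|\eta(s)|^2.$$
A cutoff of $e^{-r|t-s|}z$ shows that this is asymptotically sharp. So $2r\beta\to|z|^2$ as $r\to\infty$.

The total mass of the nonnegative function $-\Delta\beta$ is therefore $2\pi|z|^2$. By (27), $\psi_s$ is an isometry into $L^2$.

**Step 4: identification of the data.** For $t\notin\Lambda$, Steps 1 and 3 give $\psi_t=\hat\psi_tU_t$, where $U_t:V_t\to\hat V_t$ is an isometry. Evaluating at finitely many points shows that $U_t$ is smooth in $t$. Squaring and integrating the second identity in (26) gives $\dim V_t=\dim\hat V_t$, so $U_t$ is unitary.

By (26), $u_t\in L^2$. Since $L_tu_t=2\psi_t$, it follows that $u_t=2G_t\psi_t\in H^1$. So $D_tu$ and $D_t\sigma_ju$ are orthogonal to $\hat V_t$. Then (15) gives
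$$P_t\dot\psi=0,\qquad \psi T_j=P_tx_j\psi.$$
Thus $U$ is parallel and intertwines $T$ with $\hat T$.

Let $t\to\lambda\pm$. We get $\psi_\lambda\iota_\pm^*=\hat\psi_\lambda\hat\iota_\pm^{\,*}U_{\lambda\pm}$. So $\psi_\lambda=\hat\psi_\lambda U_\lambda$, where $U_\lambda\iota_\pm^*=\hat\iota_\pm^{\,*}U_{\lambda\pm}$. This implies $U_\lambda U_\lambda^*=1$. By Step 3, $U_\lambda$ is injective. It is therefore unitary, and $U_{\lambda\pm}\iota_\pm=\hat\iota_\pm U_\lambda$.

Similarly, (26) gives $w_\lambda=\hat w_\lambda U'_\lambda$ with $U'_\lambda U_\lambda'^*=1$. Suppose $w_\lambda\omega=0$. Then $(0,\omega)\perp E_x$ for all $x$, so $(0,\omega)=\mathcal D_x\eta_x$ for some $\eta_x$. By (8),
$$|\omega|=|q_\lambda\eta_x(\lambda)|\le Cr^{-1/2}|\omega|.$$
Hence $\omega=0$, and $U'_\lambda$ is unitary. Finally, the third equation in (15) and the second in (23) give $U_\lambda Q_\lambda=\hat Q_\lambda(1_S\otimes U'_\lambda)$. ∎

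## 6. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* The first assertion is Lemma 3. By Proposition 5, $\mathsf E(\mathsf N(E))\cong E\oplus E'$ as monopoles, where $E'$ is the orthogonal complement. By Theorem A, $E'$ has finite energy and its limiting eigenvalues lie in $\Lambda$. By Proposition 6,
$$\mathsf N(E)\oplus\mathsf N(E')\cong\mathsf N(\mathsf E(\mathsf N(E)))\cong\mathsf N(E).$$
All spaces in a Nahm datum are finite-dimensional, so $\mathsf N(E')=0$. Proposition 5 then embeds $E'$ in the zero bundle, so $E'=0$. Thus $\mathsf E$ and $\mathsf N$ are inverse equivalences.

If $\operatorname{tr}\mu=0$, the harmonic function $\operatorname{tr}\Phi$ tends to zero and so vanishes. Then $\det E$ is flat, and the monopole reduces to $\mathrm{SU}(N)$. A unitary isomorphism between $\mathrm{SU}(N)$ monopoles has constant determinant, so it can be rescaled to have determinant one. This proves the last assertion. ∎

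*Proof of Corollary C.* Embed $G$ in some $\mathrm U(N)$. By Theorems A and B, the associated monopole satisfies (4) and (13) in a unitary gauge. Write $\nabla=\nabla^\infty+A$, and solve $\partial_rh=-A(\partial_r)h$ with $h\to1$ at infinity. Then $h$ is unitary and $h=1+O_*(r^{-1})$. By (13),
$$\partial_r(h^{-1}\mu h)=h^{-1}[A(\partial_r),\mu]h=O_*(r^{-3}),$$
so $h^{-1}\mu h=\mu+O_*(r^{-2})$. After the gauge transformation $h$, the estimates (4) therefore still hold, and $A(\partial_r)=0$.

The reduction to $G$ is parallel along rays, so in this gauge it is pulled back from $S^2$. The restrictions of $\nabla$ to large spheres are $G$-connections converging to $\nabla^\infty$. So $\nabla^\infty$ is a $G$-connection. Likewise $\mu=\lim\Phi$ and $\kappa=\lim2r(\mu-\Phi)$ lie in the adjoint bundle of the reduction. ∎

**Flat summands, and an example.** By Theorem B, $\mathsf E(\mathcal N)$ has a flat summand exactly when $\mathcal N$ has a nonzero summand with $V=0$. This happens exactly when some $q_\lambda$ is not surjective. In particular, absence of flat summands implies $\dim W_\lambda\le2\dim V_\lambda$.

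Equality can occur. Take $\Lambda=\{-1,0,1\}$, with $V$ of rank one on both bounded intervals. Let $V_{\pm1}=W_{\pm1}=0$, $V_0=\mathbb C$ and $W_0=\mathbb C^2$. Choose $q_0$ invertible, and $T$ locally constant with the jump (3). The result is an $\mathrm{SU}(4)$ monopole without flat summands, of the kind studied in [WY]. Its type violates condition (5) of [CN, Definition 3.1]. So the class of data in [CN] must be enlarged for Theorem B to hold.
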